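\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Eigenstate thermalization in the XXX spin chain\\
with generic boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The open XXX chain is integrable for arbitrary boundary fields. We prove that
a generic boundary condition of logarithmic range makes all of its eigenstates
thermal. The two ends of a chain of $N$ spins are joined by one fixed Haar
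random gate on $O(\log N)$ spins, applied periodically, and the bulk is left
unchanged. With overwhelming probability every eigenstate satisfies the
eigenstate thermalization hypothesis with an inverse polynomial error, and
every initial state thermalizes in polynomial time. The spectral form factor
follows the random matrix ramp on a polynomial time window. We also prove
eigenstate thermalization for a time-independent boundary term drawn from the
Lorentzian ensemble.

\medskip\noindent{\it PACS:} 75.10.Pq, 05.30.-d, 05.45.Mt
\end{abstract}

\section{Introduction}

Much of what is known exactly about boundary effects in interacting quantum
systems has been learned from the Heisenberg chain. The open XXX chain keeps an
extensive family of conserved charges when arbitrary magnetic fields act on its
end spins \cite{Skl,Veg}. Unparallel fields break the $U(1)$ symmetry, and the
spectral problem in that case was solved by Cao, Yang, Shi and Wang with the
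off-diagonal Bethe ansatz \cite{Cao}; see also \cite{Nep,KMN}.

Boundary conditions fall into two classes. The first comes from solutions of
the reflection equation and contains all boundary fields. The second contains
almost everything else, and little has been proved about it. It is expected
that a generic perturbation at a single place destroys the integrable structure
of the entire spectrum. The levels should then have random matrix correlations,
and the eigenstates should obey the eigenstate thermalization hypothesis (ETH)
\cite{ETH}. The relevant form is the \emph{strong} ETH, which says that
\emph{every} eigenstate is thermal \cite{KIH}, since the same statement for
most eigenstates already holds in integrable chains \cite{BKL}. For Heisenberg
chains with one defect this picture rests on numerical work
\cite{San,Bre,Speck}.

The available proofs concern other systems. The ETH holds for Wigner matrices
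\cite{CES}. The random matrix form factor has been derived for circuits that
are random at every site \cite{CDC,BKP}, and thermalization has been proved for
classes of initial states in XX-type chains \cite{ST,Sub}. Closest to our
setting is the boundary chaos model of Fritzsch and Prosen \cite{FP}. Its bulk
is a non-interacting swap circuit, and its form factor is computed in the limit
of large local dimension.

Here we treat the interacting spin-$\frac12$ chain itself, at large length. Let
\begin{equation}\label{ham}
H=H_0+b,\qquad H_0=\sum_{j=1}^{N-1}\vec\sigma_j\cdot\vec\sigma_{j+1},
\end{equation}
where $b$ is any Hermitian operator on the spins $1$ and $N$. This includes the
Hamiltonian of \cite{Cao} as well as periodic and twisted chains. We join the
two ends by a random matrix that acts on the first and last $O(\log N)$ spins.
If the chain is drawn as a ring, this is a single defect. We prove the strong
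ETH when the defect is a periodically applied unitary gate, and also when it is
a static Lorentzian term. For the gate we prove in addition that all initial
states thermalize and that the form factor has the linear ramp. The model has
$2^N$ eigenstates but only polynomially many random parameters, none of them in
the bulk.

The proof has two parts. The first shows that an operator which almost commutes
with $H$ and with the end spins is almost a scalar, with a loss polynomial in
$N$. The exact version of this statement is familiar from quantum control
\cite{BBBG}, but its site-by-site proof loses a constant factor at every site.
We use instead the Yangian generators \cite{Dri,Ber}, which are conserved up to
boundary terms. Thus it is the integrability of the bulk that lets us prove
thermalization. Related relaxation times of dissipative chains are studied
numerically in \cite{Zni}; mixing bounds for a boundary-damped hopping model and
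for particular arrangements of noisy sites appear in \cite{Rap,Noise}.

The second part passes from this inequality to all eigenstates of one fixed
random matrix. It is an operator norm estimate of the kind studied in the
theory of strong convergence \cite{HT,Par,CGV}. We need deterministic
coefficients that are exponentially large and also act on the random factor.
For such coefficients even asymptotic freeness can fail \cite{CS}, so we give a
direct argument. It treats the gate as a multiplication operator on
polynomials, in the spirit of the path-recording method of Ma and Huang
\cite{MH}, and splits states into incoming and outgoing parts as in scattering
theory \cite{LP}.

Section 2 fixes the notation and states the results. Section 3 derives the
operator inequality from the exchange relations of the Yangian generators, and
Section 4 converts it into a mixing estimate. Eigenstate thermalization is
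proved in Section 5 and the ramp in Section 6. Section 7 discusses what remains
open. Two algebraic relations are proved in Appendix A.

\section{Floquet operator and main results}

We write $\Tr$ for the trace and $\tr$ for the normalized trace. For operators,
$\la X,Y\ra=\tr X^\dagger Y$ and $\|X\|_2^2=\la X,X\ra$, while $\|X\|$ is the
operator norm. Fix $\tau>0$, $\Gamma\ge12$ and $b_0\ge0$, and assume
$\|b\|\le b_0$. The constants $C,c>0$ and those in $O(\cdot)$ depend only on
these three numbers. Throughout, $N\ge N_0(\tau,\Gamma,b_0)$.

The boundary region and the dimension of its Hilbert space are
\[
B=\{1,\dots,r\}\cup\{N-r+1,\dots,N\},\qquad D=4^r .
\]
We assume $2r<N$ and $D\ge N^5$. Let $V$ be a Haar distributed unitary on the
spins in $B$. It is drawn once, and the Floquet operator is
\begin{equation}\label{floq}
U=Ve^{-i\tau H}.
\end{equation}
Put
\begin{equation}
T=\lfloor D^{1/5}\rfloor\ge N,\qquad \delta=N^{40}D^{-1/10}.
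\end{equation}
For any $\alpha>0$, the choice $r=\lceil5(40+\alpha)\log_2N\rceil$ gives
$\delta\le N^{-\alpha}$, with $T$ polynomial in $N$. We have not optimized the
exponents.

Let $\cO$ be a deterministic family of at most $4^T$ Hermitian operators of
norm at most one, each a product of an operator on $B$ and an operator on its
complement. For example, $\cO$ can consist of all $4^N$ Pauli strings. The
factor outside $B$ need not be local.

\begin{Theorem}\label{T1}
With probability at least $1-2^{-T}$, for every $O\in\cO$ and every unit vector
$\psi$,
\begin{equation}\label{therm}
\frac1T\sum_{t=0}^{T-1}\big|\la U^t\psi,OU^t\psi\ra-\tr O\big|\le\delta .
\end{equation}
On this event every orthonormal eigenbasis $\{\psi_k\}$ of $U$ satisfies
\begin{equation}\label{eth}
|\la\psi_k,O\psi_l\ra-\delta_{kl}\tr O|\le2\delta
\qquad\text{for all $k,l$ and all $O\in\cO$.}
\end{equation}
\end{Theorem}

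Taking the Pauli strings, we see that the reduced state of every eigenvector on
every set of $\ell$ spins is within $2^\ell\delta$ of the maximally mixed state
in trace norm. Since $\psi$ is arbitrary, (\ref{therm}) also holds on every
later window of $T$ periods.

\begin{Theorem}\label{T2}
For every integer $t$ with $N^{40}\le t\le c\sqrt D$,
\begin{equation}
\Ex\,|\Tr U^t|^2=t\,\big(1+O(t^2/D)\big).
\end{equation}
\end{Theorem}

The value $t$ is that of a Haar unitary on all $N$ spins.

For the static problem let $G=i(1+V)(1-V)^{-1}$. This is a Hermitian matrix on
$B$ from the Lorentzian ensemble \cite{Bro}. Put
\begin{equation}
H_G=H+\Gamma G,\qquad w_E=\big((H-E)^2+\Gamma^2\big)^{-1}.
\end{equation}
As in Lloyd's model \cite{Llo}, averaging over the phase of $V$ gives
$\Ex(H_G-z)^{-1}=(H+i\Gamma-z)^{-1}$ for $\operatorname{Im}z<0$. Hence $w_E$,
once normalized, is the averaged microcanonical state of $H_G$ at energy $E$.
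The same formula shows that the expected fraction of eigenvalues outside
$[-4N,4N]$ is $O(1/N)$.

\begin{Theorem}\label{T3}
With probability at least $1-2^{-T}$, every unit vector $\psi$ with
$H_G\psi=E\psi$ and $|E|\le4N$ satisfies
\begin{equation}
\Big|\la\psi,O\psi\ra-\frac{\tr Ow_E}{\tr w_E}\Big|\le\delta
\qquad\text{for all }O\in\cO .
\end{equation}
\end{Theorem}

These results depend on the bulk. With the Ising coupling
$\sigma_j^z\sigma_{j+1}^z$ in (\ref{ham}), for instance, every $\sigma^z_j$
outside $B$ would be conserved.

\section{Exchange relations of the Yangian generators}

Introduce
\begin{equation}
\vec S=\sum_j\vec\sigma_j,\qquad
\vec Q=\sum_{j<k}\vec\sigma_j\times\vec\sigma_k,\qquad
\vec\Delta=\vec\sigma_1-\vec\sigma_N ,
\end{equation}
so that $\|S^a\|\le N$ and $\|Q^a\|\le N^2$. Repeated spin indices are summed,
and so are the components in inner products and norms of triples. An operator
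is a \emph{singlet} if it commutes with $\vec S$. A triple $\vec X$ is a
\emph{vector} if $[S^b,X^a]=2i\epsilon_{bac}X^c$. The triple $\vec Q$ is a
vector.

The bond $\vec\sigma_j\cdot\vec\sigma_{j+1}$ commutes with
$\vec\sigma_j+\vec\sigma_{j+1}$, and its commutator with
$\vec\sigma_j\times\vec\sigma_{j+1}$ is $-4i(\vec\sigma_j-\vec\sigma_{j+1})$.
Summing over $j$ gives the well-known relations
\begin{equation}\label{exch}
[H_0,\vec S]=0,\qquad [H_0,\vec Q]=-4i\vec\Delta .
\end{equation}

Let $\eta_0$ be the normalized partial trace over the spins $1$ and $N$,
regarded as an orthogonal projection on operators. For real $\omega$ put
$\cD F=[H_0,F]-\omega F$. This map is self-adjoint. Both $\cD$ and $\eta_0$
commute with global rotations.

\begin{Lemma}\label{L1}
If $F=\eta_0F$ and $F$ is orthogonal to the singlets, then
$\|F\|_2\le CN^5\|\cD F\|_2$.
\end{Lemma}

\begin{proof}
Put $\vec J=[\vec S,F]$ and $\vec A=[\vec Q,F]$. The Casimir operator of the
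adjoint action has eigenvalues $4j(j+1)$ with integer $j$, so
$\|\vec J\|_2^2\ge8\|F\|_2^2$.

Let $\vec S_{\rm in},\vec Q_{\rm in}$ be the generators of the spins
$2,\dots,N-1$. Then
$\vec Q=\vec Q_{\rm in}+\vec\Delta\times\vec S_{\rm in}
+\vec\sigma_1\times\vec\sigma_N$, and hence
\begin{equation}\label{split}
\vec A=[\vec Q_{\rm in},F]+\vec\Delta\times\vec J .
\end{equation}
Both $\vec J$ and $[\vec Q_{\rm in},F]$ act trivially on the end spins. Since
$\tr\Delta^a=0$ and $\tr\Delta^a\Delta^b=2\delta_{ab}$,
\[
\la\vec A,\vec\Delta\times\vec J\ra=\|\vec\Delta\times\vec J\|_2^2
=4\|\vec J\|_2^2 .
\]
By (\ref{exch}) and $[\vec\Delta,F]=0$,
\[
\cD\vec J=[\vec S,\cD F],\qquad \cD\vec A=[\vec Q,\cD F],\qquad
\cD(\vec Q\times\vec J)=-4i\vec\Delta\times\vec J+\vec Q\times\cD\vec J .
\]
Pair the last identity with $\vec A$ and use the self-adjointness of $\cD$:
\[
16\|\vec J\|_2^2\le|\la\cD\vec A,\vec Q\times\vec J\ra|
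+|\la\vec A,\vec Q\times\cD\vec J\ra|\le CN^5\|F\|_2\|\cD F\|_2 .\qedhere
\]
\end{proof}

\begin{Lemma}\label{L2}
Every traceless singlet satisfies $\|F\|_2\le CN^3\log N\,\|[\vec Q,F]\|_2$.
\end{Lemma}

\begin{proof}
On traceless singlets define, with $\vec A=[\vec Q,F]$,
\begin{equation}\label{cas}
\cC F=[Q^a,[Q^a,F]]+4i[\vec S\cdot\vec Q,F]=[Q^a,A^a]+4iS^aA^a .
\end{equation}
The operator $\vec S\cdot\vec Q$ is Hermitian, so
$\operatorname{Re}\la F,\cC F\ra=\|\vec A\|_2^2$. Thus $e^{-t\cC}$ is a
contraction for $t\ge0$. Also $\|\cC F\|_2\le CN^2\|\vec A\|_2$ and
$\|\cC\|\le CN^4$.

The traceless singlets are the orthogonal sum of the spaces $\mathcal H_x$,
$2\le x\le N$, where $\mathcal H_x$ consists of the singlets $F^a\sigma_x^a$
with $F^a$ supported to the left of $x$. We show that $\cC$ is triangular in
this decomposition and that its diagonal blocks are strictly dissipative.

Let $F$ be a singlet supported on $[1,x]$. Mark the generators of $[1,x]$ and
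of $[x+1,N]$ by one and two primes, so that
$\vec Q=\vec Q'+\vec S'\times\vec S''+\vec Q''$. Then $\vec A=[\vec Q',F]$ is a
vector supported on $[1,x]$, and
\[
[(\vec S'\times\vec S'')^a,A^a]
=2i\epsilon_{abd}\epsilon_{bac}A^cS''^d=-4iS''^aA^a .
\]
This cancels the part of $4iS^aA^a$ that contains $\vec S''$. So $\cC F$ is
supported on $[1,x]$, which proves triangularity.

Next let $F=F^a\sigma^a_x\in\mathcal H_x$ be Hermitian, and put
$\vec S^\circ=\sum_{j<x}\vec\sigma_j$. The triple $F^a$ is a vector, so
\[
\tr(\vec S^\circ\cdot\vec\sigma_x\,F^2)
=i\epsilon_{cab}\tr(S^{\circ c}F^aF^b)
=\tfrac i2\epsilon_{cab}\tr([S^{\circ c},F^a]F^b)=-2\|F\|_2^2 .
\]
Moreover $[Q'^a,\sigma_x^a]=4i\vec S^\circ\cdot\vec\sigma_x$. Therefore
\[
8\|F\|_2^2=|\tr(\sigma_x^a[Q'^a,F^2])|
=|\tr\sigma_x^a(A^aF+FA^a)|\le2\sqrt3\,\|\vec A\|_2\|F\|_2 ,
\]
and $\|\vec A\|_2^2\ge5\|F\|_2^2$. Both sides are additive over the Hermitian
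and anti-Hermitian parts of $F$. Hence
$\operatorname{Re}\la F,\cC F\ra\ge5\|F\|_2^2$ on all of $\mathcal H_x$.

Expand $e^{-t\cC}$ in a Dyson series around the block diagonal part of $\cC$.
The remaining part is strictly triangular and has norm at most $M=CN^4$, so the
series terminates:
\[
\|e^{-t\cC}\|\le e^{-5t}\sum_{k<N}\frac{(Mt)^k}{k!}\le M^Ne^{-4t}.
\]
This is at most $\frac12$ at some $t\le CN\log N$. At that time contractivity
gives
\[
\tfrac12\|F\|_2\le\|F-e^{-t\cC}F\|_2\le t\|\cC F\|_2
\le CN^3\log N\,\|\vec A\|_2 .\qedhere
\]
\end{proof}

\begin{Proposition}\label{P1}
For every traceless $F$ and every real $\omega$,
\begin{equation}\label{poinc}
\|F\|_2\le CN^{12}\big(\|F-\eta_0F\|_2+\|[H,F]-\omega F\|_2\big).
\end{equation}
\end{Proposition}

\begin{proof}
Since $\|H\|\le4N$, the claim is immediate for $|\omega|>16N$. Otherwise put
$F'=\eta_0F$. It commutes with $b$, so
\begin{equation}\label{red}
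\|\cD F'\|_2\le\|[H,F]-\omega F\|_2+24N\|F-F'\|_2 .
\end{equation}
Write $F'=F_s+F_n$, where $F_s$ is the singlet component. Both parts are fixed
by $\eta_0$, and $\cD F_s$ is orthogonal to $\cD F_n$. Lemma \ref{L1} gives
$\|F_n\|_2\le CN^5\|\cD F'\|_2$.

The triple $[\vec Q,F_s]$ is a vector, hence orthogonal to the singlets. By
(\ref{split}) it is fixed by $\eta_0$, and
$\cD[\vec Q,F_s]=[\vec Q,\cD F_s]$. A second application of Lemma \ref{L1}
gives $\|[\vec Q,F_s]\|_2\le CN^7\|\cD F'\|_2$. By Lemma \ref{L2},
$\|F_s\|_2\le CN^{10}\log N\,\|\cD F'\|_2$. Together with (\ref{red}) this
proves (\ref{poinc}).
\end{proof}

\section{The boundary channels}

Let $\cA$ be the algebra of operators supported outside $B$, and let $\eta$ be
the normalized partial trace over $B$, which maps onto $\cA$. We use the
submultiplicative norm
\[
\|M\|_\pi=\inf\Big\{\sum_\alpha\|A_\alpha\|\,\|B_\alpha\|:\
M=\sum_\alpha A_\alpha\otimes B_\alpha\Big\}\ \ge\|M\|,
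\]
where $A_\alpha$ acts on $B$ and $B_\alpha\in\cA$. Two bonds join $B$ to its
complement, and their sum has $\pi$-norm at most $6$. The Dyson series in these
bonds gives $\|e^{isH}\|_\pi\le e^{6|s|}$.

From now on $u$ denotes either $e^{-i\tau H}$ or the Cayley transform
\begin{equation}
u_E=(H-E-i\Gamma)R_E=1-2i\Gamma R_E,\qquad R_E=(H-E+i\Gamma)^{-1},
\end{equation}
with $|E|\le4N$. From $R_E=-i\int_0^\infty e^{is(H-E)-\Gamma s}ds$ we get
$\|R_E\|_\pi\le(\Gamma-6)^{-1}$. In both cases, therefore,
\begin{equation}\label{kappa}
\|u\|_\pi\le\kappa:=\max(e^{6\tau},5).
\end{equation}
Define on $\cA$
\begin{equation}
\Phi_+(Y)=\eta(u^\dagger Yu),\qquad \Phi_-(Y)=\eta(uYu^\dagger).
\end{equation}
These maps are unital, trace preserving, completely positive and adjoint to
each other. They are contractions for both $\|\cdot\|$ and $\|\cdot\|_2$.

\begin{Proposition}\label{P2}
Put $t_0=N^{35}$. For every traceless $Y\in\cA$,
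\begin{equation}\label{mix}
\|\Phi_\pm^tY\|_2\le8^{-N}\|Y\|_2\quad(t\ge t_0),\qquad
\sum_{t\ge0}\|\Phi_\pm^tY\|\le2t_0\|Y\| .
\end{equation}
\end{Proposition}

\begin{proof}
Let $\|Y\|_2=1$, $|z|=1$ and $d=\|\Phi_+Y-zY\|_2$. We claim that
$d\ge N^{-33}$. First,
\begin{equation}\label{almost}
\|u^\dagger Yu-zY\|_2^2=2-2\operatorname{Re}\la zY,\Phi_+Y\ra\le2d .
\end{equation}

\emph{The case $u=e^{-i\tau H}$.} Let $\omega_k$, $k\in\mathbb Z$, be the
solutions of $e^{i\omega\tau}=z$, and put
\[
Y(s)=e^{isH}Ye^{-isH},\qquad
F_k=\frac1\tau\int_0^\tau e^{-i\omega_ks}Y(s)\,ds .
\]
Parseval's identity gives $\sum_k\|F_k\|_2^2=1$. Integrating the derivative of
the integrand and using (\ref{almost}), we get
$\|[H,F_k]-\omega_kF_k\|_2\le\sqrt{2d}/\tau$. If $|\omega_k|>16N$, this implies
$\|F_k\|_2\le C\sqrt d/|\omega_k|$. These modes contribute at most $Cd$ to
Parseval's sum.

Regard $b$ as a bond of a ring. By the Lieb--Robinson bound \cite{LR}, for
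$|s|\le\tau$ the evolved end spins are within $Ce^{-20r}\le CN^{-20}$ in norm
of operators supported in $B$. The latter commute with $Y$. Since $\eta_0$ is
the average over conjugations by Pauli matrices of the end spins, we obtain
$\|F_k-\eta_0F_k\|_2\le CN^{-20}$. Applying (\ref{poinc}) to the remaining
$O(N)$ modes gives $1\le CN^{25}(d+N^{-40})$. Hence $d\ge cN^{-25}$.

\emph{The case $u=u_E$.} Put $K=H-E$ and $\Lambda=\|K+i\Gamma\|\le9N$. Multiply
$u^\dagger Yu-zY$ by $K-i\Gamma$ on the left and by $K+i\Gamma$ on the right.
The result is
\[
X=(1-z)(KYK+\Gamma^2Y)-i\Gamma(1+z)[H,Y],\qquad \|X\|_2\le\Lambda^2\sqrt{2d}.
\]
The string $P=\sigma_2^z\sigma_3^z\sigma_5^z\sigma_6^z$ is supported in $B$.
Expand $X$ in Pauli strings on the spins $2,\dots,6$. The string $P$ arises
only from the bonds $(2,3)$ and $(5,6)$ in $KYK$, so $\la PY,X\ra=2(1-z)$.
Thus $|1-z|\le\Lambda^2\sqrt d$.

We may assume $\Lambda^2\sqrt d\le1$, since otherwise the claim holds. Then
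$|1+z|\ge1$, and the formula for $X$ gives $\|[H,Y]\|_2\le C\Lambda^4\sqrt d$.
As $Y=\eta_0Y$, (\ref{poinc}) yields $d\ge cN^{-32}$. This proves the claim.

On traceless operators the resolvent of $\Phi_+$ is therefore bounded by
$M=N^{33}$ on the unit circle, and by $2M$ for $1-\frac1{2M}\le|z|\le1$. There
is no spectrum outside the unit disc, so Cauchy's formula gives
\[
\|\Phi_\pm^tY\|_2\le2Me^{-t/(2M)}\|Y\|_2 .
\]
This implies the first bound in (\ref{mix}). For the second, use contractivity
when $t<t_0$ and $\|\cdot\|\le2^{N/2}\|\cdot\|_2$ when $t\ge t_0$.
\end{proof}

\section{Eigenstate thermalization}

Proposition \ref{P2} describes the average evolution when a new gate is drawn
at each period. We now treat a gate that is drawn only once.

Let $\cK_n$ be the space of functions $\Psi:U(D)\to(\mathbb C^2)^{\otimes N}$
that are polynomials of degree at most $n$ in the entries of $V$ and $\bar V$.
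It carries the inner product of $L^2$ for the Haar measure. Deterministic
operators act pointwise, and multiplication by $V$ maps $\cK_n$ isometrically
into $\cK_{n+1}$.

In Appendix A we construct Hermitian operators $p$ and $q$ which preserve every
$\cK_n$, commute with $\cA$, and satisfy
\begin{equation}\label{pq}
V^\dagger pV=1-q .
\end{equation}
Moreover, if $\gamma=n^2/D\le1$, then on $\cK_n$, for every deterministic $M$,
\begin{equation}\label{free}
\|pMp-\eta(M)p\|+\|qMq-\eta(M)q\|+\|qMp\|\le C\gamma\|M\|_\pi .
\end{equation}
Taking $M=1$ shows that $p$ and $q$ are projections up to $O(\gamma)$, and in
particular that their norms are bounded. Informally, $p$ selects outgoing
states, in which the last step has created a factor $V$. The operator $q$
selects incoming states, in which the next step will cancel a factor
$V^\dagger$.

\begin{Proposition}\label{P3}
Let $U=Vu$, with $u$ as in Section 4. Let $O$ be deterministic, Hermitian and
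traceless, with $\|O\|_\pi\le2$. With probability at least $1-2^{-6T}$,
\begin{equation}\label{gate}
\sup_{\|\psi\|=1}\frac1T\sum_{t=0}^{T-1}|\la U^t\psi,OU^t\psi\ra|
\le\frac{Ct_0}{\sqrt T}.
\end{equation}
\end{Proposition}

\begin{proof}
Take $n=5T^2$, so that $\gamma\le25/T$. Let $\Psi\in\cK_{4T^2}$ be a unit
vector. For $0\le t\le T$ put $\Psi_t=U^t\Psi\in\cK_n$ and
$\la X\ra_t=\la\Psi_t,X\Psi_t\ra$.

\emph{Step 1: at most times the state is incoming or outgoing.} Put
$q'=u^\dagger qu$. By (\ref{pq}),
\[
\theta:=1-p-q'=U^\dagger pU-p .
\]
By (\ref{free}) and (\ref{kappa}), $q'p=u^\dagger(qup)=O(\gamma)$. Hence
$\theta^2=\theta+O(\gamma)$, and
\[
\sum_{t<T}\|\theta\Psi_t\|^2=\la p\ra_T-\la p\ra_0+O(T\gamma)\le C .
\]
With $\varepsilon_t=\|\theta\Psi_t\|+\gamma$, the Cauchy--Schwarz inequality
gives
\begin{equation}\label{turn}
\sum_{t<T}\varepsilon_t\le C\sqrt T .
\end{equation}

\emph{Step 2: the two parts evolve by $\Phi_+$ and $\Phi_-$.} For $Y\in\cA$
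define
\[
f_t(Y)=\la Yp\ra_t,\qquad g_t(Y)=\la u^\dagger Yqu\ra_t .
\]
Both are bounded by $C\|Y\|$. Put $O_+=\eta(O)$ and $O_-=\eta(uOu^\dagger)$.
Insert $1=p+q'+\theta$ on both sides of $O$. The terms containing $\theta$
contribute $O(\varepsilon_t)$, and $q'Op=u^\dagger q(uO)p=O(\gamma)$. Applying
(\ref{free}) to $pOp$ and to $q'Oq'=u^\dagger q(uOu^\dagger)qu$, we find
\begin{equation}\label{dec}
\la O\ra_t=f_t(O_+)+g_t(O_-)+O(\varepsilon_t).
\end{equation}

Since $Y$ commutes with $V$, (\ref{pq}) gives $f_{t+1}(Y)=\la Y'(1-q')\ra_t$
with $Y'=u^\dagger Yu$. The operator $Y'$ commutes with the approximate
projection $1-q'=p+\theta$. So we may replace $Y'(1-q')$ by
$(p+\theta)Y'(p+\theta)$ at a cost $O(\gamma\|Y\|)$. As
$\|Y'\|_\pi\le\kappa^2\|Y\|$, (\ref{free}) yields
\begin{equation}\label{out}
f_{t+1}(Y)=f_t(\Phi_+Y)+O(\|Y\|\varepsilon_t).
\end{equation}
Likewise $g_{t-1}(Y)=\la Y(1-p)\ra_t$ for $t\ge1$, and $Y$ commutes with
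$1-p=q'+\theta$. The same argument gives
\begin{equation}\label{in}
g_{t-1}(Y)=g_t(\Phi_-Y)+O(\|Y\|\varepsilon_t).
\end{equation}

\emph{Step 3: summation over time.} Fix signs $c_0,\dots,c_{T-1}\in\{\pm1\}$
and put
\[
Y_t=\sum_{s=t}^{T-1}c_s\Phi_+^{s-t}O_+,\qquad
Z_t=\sum_{s=0}^{t}c_s\Phi_-^{t-s}O_-,\qquad Y_T=Z_{-1}=0 .
\]
The operators $O_\pm$ are traceless, so (\ref{mix}) gives
$\|Y_t\|,\|Z_t\|\le4t_0$. We have $c_tO_+=Y_t-\Phi_+Y_{t+1}$ and
$c_tO_-=Z_t-\Phi_-Z_{t-1}$. By (\ref{dec})--(\ref{in}),
\[
c_t\la O\ra_t=f_t(Y_t)-f_{t+1}(Y_{t+1})+g_t(Z_t)-g_{t-1}(Z_{t-1})
+O(t_0\varepsilon_t),
\]
where the term with $Z_{-1}$ is zero. The sum over $t$ telescopes. By
(\ref{turn}), the Hermitian matrix polynomial $X=\sum_{t<T}c_tU^{-t}OU^t$
satisfies
\begin{equation}\label{form}
|\la\Psi,X\Psi\ra|\le\rho:=Ct_0\sqrt T
\qquad\text{for all unit }\Psi\in\cK_{4T^2}.
\end{equation}

\emph{Step 4: from polynomials to a fixed gate.} By (\ref{form}), the
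compression of $X$ to $\cK_{4T^2}$ has norm at most $\rho$. Multiplication by
$X$ raises the degree by at most $2T$. If $e$ is a constant unit vector, then
$X^je\in\cK_{4T^2}$ for all $j\le2T$, and hence
$\|X^{2T}e\|_{L^2}\le\rho^{2T}$. Summing over an orthonormal basis,
\[
\Ex\,\|X\|^{4T}\le\Ex\Tr X^{4T}\le2^N\rho^{4T}.
\]
So $\|X\|>4\rho$ has probability at most $2^{N-8T}$. Take a union bound over
the $2^T$ choices of signs, and recall that $N\le T$. For a given $\psi$, choose
$c_t$ to be the sign of $\la U^t\psi,OU^t\psi\ra$. This gives (\ref{gate}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Apply Proposition \ref{P3} with $u=e^{-i\tau H}$ to each operator $O-\tr O$,
$O\in\cO$. A union bound gives (\ref{therm}), because $Ct_0/\sqrt T\le\delta$.
By polarization, the time average of $|\la U^t\psi,(O-\tr O)U^t\psi'\ra|$ is at
most $2\delta$ for any two unit vectors. For eigenvectors this modulus does not
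depend on $t$, which proves (\ref{eth}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume $\delta\le2$. Let $H_G\psi=E\psi$ and $\chi=(1-V)^{-1}\psi$. Then
$G\psi=i(2\chi-\psi)=i(2V\chi+\psi)$, so
\[
(H-E-i\Gamma)\psi=-2i\Gamma\chi,\qquad (H-E+i\Gamma)\psi=-2i\Gamma V\chi .
\]
Thus $\psi$ is proportional to $R_E\varphi$, where $\varphi$ is a unit vector
with $Vu_E\varphi=\varphi$.

Take a grid of mesh $T^{-2}$ in $[-4N,4N]$. At each grid point apply
Proposition \ref{P3} to the traceless parts of $R_E^\dagger OR_E$,
$O\in\cO\cup\{1\}$. The total failure probability is less than $2^{-T}$. The
derivatives of $u_E$ and $R_E$ in $E$ have norm at most one. So (\ref{gate})
extends to all $|E|\le4N$ with an additional error $O(1/T)$.

Evaluating on the invariant vector $\varphi$, and using $R_ER_E^\dagger=w_E$,
we obtain
\[
\la\psi,O\psi\ra=\frac{\la\varphi,R_E^\dagger OR_E\varphi\ra}
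{\la\varphi,R_E^\dagger R_E\varphi\ra}
=\frac{\tr Ow_E+O(t_0/\sqrt T)}{\tr w_E+O(t_0/\sqrt T)} .
\]
Here $\tr w_E\ge(9N)^{-2}$ and $N^2t_0/\sqrt T\le C\delta/N^3$. The theorem
follows.
\end{proof}

\section{Spectral form factor}

We prove Theorem \ref{T2}. As in the large-dimension calculations of
\cite{CDC,FP}, the ramp comes from cyclic pairings. The task is to bound the
other pairings when $D$ is far smaller than $2^N$.

Let $u=e^{-i\tau H}$. The function $h(V)=\Tr(Vu)^t$ is a homogeneous polynomial
of degree $t$ in the entries of $V$. Let $W$ be a $D\times D$ matrix of
independent centered complex Gaussians of variance $1/D$. Then
\begin{equation}\label{gin}
\Ex|h(V)|^2=\big(1+O(t^2/D)\big)\,\Ex|h(W)|^2 .
\end{equation}
Indeed, these polynomials split into inequivalent irreducible representations
of $U(D)\times U(D)$, labelled by the partitions $\lambda$ of $t$. Both inner
products are invariant, so the components are orthogonal for both, and the two
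products are proportional on each component. Evaluation on the Schur function
$s_\lambda$ gives the ratio $\prod_{(i,j)\in\lambda}(1+(j-i)/D)$ of the Gaussian
to the Haar product \cite{FR}. This ratio is $1+O(t^2/D)$.

Write $u=\sum_\alpha A_\alpha\otimes B_\alpha$ with
$\sum\|A_\alpha\|\|B_\alpha\|\le2\kappa$. Then
\[
h(W)=\sum_{\alpha_1,\dots,\alpha_t}\Tr(WA_{\alpha_1}\cdots WA_{\alpha_t})\,
\Tr(B_{\alpha_1}\cdots B_{\alpha_t}).
\]
Wick's rule gives $\Ex|h(W)|^2=\sum_\pi w(\pi)$. Here $\pi$ runs over the
permutations of $\mathbb Z_t$ and pairs the $i$th factor $W$ with the $\pi(i)$th
factor $\bar W$. Call the link $i$, which carries $\alpha_i$, \emph{matched} if
$\pi(i+1)=\pi(i)+1$. Let $k$ be the number of unmatched links.

The index loops on $B$ are the cycles of $i\mapsto\pi^{-1}(\pi(i+1)-1)$. A
matched link is a fixed point, and forms a loop with the conjugate link
$\pi(i)$. Including one factor $1/D$ and summing over the two labels, it
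contributes
\[
\sum_{\alpha,\beta}\tr(A_\alpha A_\beta^\dagger)\,B_\alpha\otimes\bar B_\beta .
\]
This is the matrix of $\Phi_-$. The permutations with $k=0$ are the $t$ cyclic
shifts. By (\ref{mix}), each of them contributes
\begin{equation}\label{cyc}
\Tr\Phi_-^t=1+O(2^{-N})=1+O(1/D).
\end{equation}

Every other permutation has $k\ge2$. Fix the labels of its $k$ unmatched links
and of the $k$ unmatched conjugate links. These links form at most $k/2$ loops
on $B$. Together with the remaining factor $D^{-k}$, the loops contribute at
most $D^{-k/2}\prod\|A\|$ in modulus.

The matched links form $k$ runs of lengths $m_1,\dots,m_k\ge0$, with sum $t-k$.
The same runs occur in the conjugate trace, in some order $\nu$. Let
$K^{(i)}_j$ be Kraus operators of $\Phi_-^{m_i}$. The contribution from outside
$B$ has the form
\[
\sum_{j_1,\dots,j_k}\Tr\Big(\prod_{i=1}^kK^{(i)}_{j_i}B_i\Big)\,
\overline{\Tr\Big(\prod_{i=1}^kK^{(\nu(i))}_{j_{\nu(i)}}B'_i\Big)} ,
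\]
where $B_i$ and $B_i'$ sit on the unmatched links. Apply the Cauchy--Schwarz
inequality to this sum. For the first factor,
\[
\sum_{j_1,\dots,j_k}\Big|\Tr\prod_iK^{(i)}_{j_i}B_i\Big|^2
=\Tr\prod_i\Phi_-^{m_i}(B_i\otimes\bar B_i)
\le\|\Phi_-^{\max m_i}\|_1\prod_i\|B_i\|^2 ,
\]
and the same bound, with $B_i'$, holds for the second. Here $\|\cdot\|_1$ is
the trace norm of a map on the Hilbert space $(\cA,\|\cdot\|_2)$. It is always
at most $4^N$. If $k\le N$, then $\max m_i\ge t/N-1\ge t_0$, and by (\ref{mix})
it is at most $2$. Summing over the remaining labels gives
\[
|w(\pi)|\le(2\kappa)^{2k}D^{-k/2}\times
\begin{cases}2,&k\le N,\\4^N,&k>N.\end{cases}
\]

A permutation is determined by its unmatched links, the cyclic order of the
images of the $k$ blocks between them, and one overall shift. So at most
$t^{k+1}$ permutations have $k$ unmatched links. Put $x=4\kappa^2t/\sqrt D$,
and choose $c$ so that $x\le1/8$. The total contribution of $k\ge2$ is at most
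\[
t\Big(2\sum_{k\ge2}x^k+4^N\sum_{k>N}x^k\Big)\le Ctx^2=O(t^3/D).
\]
With (\ref{gin}) and (\ref{cyc}) this proves Theorem \ref{T2}. \qed

\section{Discussions}

The XXX chain with arbitrary boundary fields has the Bethe ansatz spectrum found
in \cite{Cao}. We have shown that the same bulk, closed by a generic boundary
gate on $O(\log N)$ spins, has only thermal eigenstates. It relaxes from every
initial state in polynomial time and has the random matrix ramp. A time at
least of order $N$ is needed for relaxation, by the Lieb--Robinson bound.
Sections 5 and 6 use the bulk only through (\ref{kappa}) and (\ref{mix}), so
Theorems \ref{T1} and \ref{T2} extend to any chain with these two properties.

Several stronger statements are expected and are not proved here. Numerical work
suggests that a defect of bounded size is enough, and that the error in
(\ref{eth}) is exponentially small in $N$. Our ramp stops at polynomial times,
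so it does not give level repulsion on the scale of the mean spacing. The proof
uses one gate that touches both ends, and does not cover a gate at one end of
an open chain.

Finally, the Lorentzian matrix in Theorem \ref{T3} has heavy tails and can
absorb an extensive energy. Accordingly, the state defined by $w_E$ has entropy
$N\log2-O(\log N)$. A bounded static boundary term should give the ETH at finite
temperature. A proof would need a version of Proposition \ref{P1} inside an
energy shell.

\section*{Appendix A: Proof of (\ref{pq}) and (\ref{free})}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

For anti-Hermitian $X$ let
\[
L_Xf(V)=\tfrac{d}{ds}f(e^{sX}V)\big|_{s=0},\qquad
R_Xf(V)=\tfrac{d}{ds}f(Ve^{sX})\big|_{s=0},
\]
and extend complex linearly in $X$. These derivations preserve the polynomials
of degree at most $n$. Invariance of the Haar measure gives
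$L_X^\dagger=L_{X^\dagger}$ and $R_X^\dagger=R_{X^\dagger}$. With the matrix
units $E_{ij}$ on $B$, define
\begin{equation}
p=\frac1D\sum_{i,j}E_{ji}\,L_{E_{ij}},\qquad
q=-\frac1D\sum_{i,j}E_{ji}\,R_{E_{ij}} .
\end{equation}
These operators are Hermitian, preserve $\cK_n$ and commute with $\cA$.

At the point $V$ we have $L_X=R_{V^\dagger XV}$. The tensor
$\sum E_{ji}\otimes E_{ij}$ is invariant under conjugation by $V\otimes V$.
Since $\sum E_{ji}E_{ij}=D$, the Leibniz rule gives
\[
p(V\Psi)=V\Psi+\frac1DV\sum_{i,j}(V^\dagger E_{ji}V)\,R_{V^\dagger E_{ij}V}\Psi
=V(1-q)\Psi .
\]
This is (\ref{pq}).

Let $\mathcal W$ be the span of the functions $V_{kl}$. It is a tensor product
of two copies of $\mathbb C^D$, for the row and the column index.
Multiplication maps
$\bigoplus_{a+a'\le n}\mathcal W^{\otimes a}\otimes\bar{\mathcal W}^{\otimes a'}$
onto the polynomials of degree at most $n$, and it intertwines the unitary
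actions of $U(D)\times U(D)$. The space of polynomials is therefore unitarily
equivalent to a subrepresentation of this direct sum. So it suffices to prove
(\ref{free}) on each tensor space, with $L$ and $R$ acting by the Leibniz rule.

On a single factor,
\begin{align*}
L_{E_{ij}}V_{kl}&=\delta_{ik}V_{jl},&
L_{E_{ij}}\bar V_{kl}&=-\delta_{jk}\bar V_{il},\\
R_{E_{ij}}V_{kl}&=\delta_{jl}V_{ki},&
R_{E_{ij}}\bar V_{kl}&=-\delta_{il}\bar V_{kj}.
\end{align*}
Now $D^{-1}\sum E_{ji}\otimes E_{ji}$ is the projection onto the maximally
entangled vector, while $\sum E_{ji}\otimes E_{ij}$ is the swap and has norm
one. Hence, in operator norm,
\begin{equation}\label{epr}
p=\sum_{m\in I}e_m+O(n/D),\qquad q=\sum_{m\in I'}e_m+O(n/D).
\end{equation}
Here $I$ lists the row spaces of the factors $\mathcal W$, and $I'$ the column
spaces of the factors $\bar{\mathcal W}$. The operator $e_m$ is the maximally
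entangled projection between $B$ and the space $m$. The sets $I$ and $I'$ are
disjoint and have at most $n$ elements in total.

Let $M=A\otimes Y$ with $Y\in\cA$. Then $e_mMe_m=\eta(M)e_m$. Also
$e_mA=e_mA^{\mathsf T}_m$, where the transpose acts on the space $m$. For
$m\ne m'$ it commutes with $e_{m'}$, and $\|e_me_{m'}\|=1/D$. By linearity, for
every $M$,
\[
e_mMe_m=\eta(M)e_m,\qquad \|e_mMe_{m'}\|\le\|M\|_\pi/D\quad(m\ne m').
\]
Insert (\ref{epr}) into the three products in (\ref{free}). There are at most
$n^2$ off-diagonal terms. Each sum in (\ref{epr}) has norm at most $n$, so the
remainders also contribute $O(n^2\|M\|_\pi/D)$. This proves (\ref{free}).

\end{document}
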